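\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Tr}{Tr}

\title{The Siegel--Shidlovskii theorem for hypergeometric series with algebraic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the values of entire hypergeometric series at algebraic points. For rational parameters these series give $E$-functions, and the theorems of Siegel, Shidlovskii and Beukers show that every algebraic relation between their values comes from a relation between the functions. We prove the same for arbitrary algebraic parameters, for which the series are in general not $E$-functions. The proof uses type~I approximants that are polynomials in the parameters as well as in the variable, together with an arithmetic zero estimate on a grid of contiguous parameters. We give two applications. First, the sum of a hypergeometric series with algebraic terms, whose term ratio tends to zero, is transcendental unless the series telescopes. Secondly, the non-zero zeros of the Bessel function $J_\nu$ are transcendental for every algebraic order $\nu$.
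\end{abstract}

\section{Introduction}

A type I Hermite--Pad\'e approximation to power series $g_0,\dots,g_r$ is a combination $\sum_j P_jg_j$, with polynomial coefficients, that vanishes to a high order at the origin. Such combinations are the basic tool for proving that values of the $g_j$ are irrational or transcendental (see \cite{FN,Shidlovskii} for an introduction). We will apply them to the entire hypergeometric series
\begin{equation}\label{HS}
 f(w;\vec a,\vec b)=\sum_{k\geq0}\frac{(\vec a)_k}{(\vec b)_k}\,w^k,\qquad \vec a\in\C^p,\quad \vec b\in(\C\setminus\Z_{\leq0})^q,\quad 0\leq p<q.
\end{equation}
Here $(a)_k=a(a+1)\cdots(a+k-1)$ and $(\vec a)_k=\prod_i(a_i)_k$. Up to normalization, these are the moment generating functions of the Bessel-like setting of Wolfs \cite{Wolfs}. He used the associated multiple orthogonal polynomials to prove that $1$ and the values of $q$ contiguous series are $\Q$-linearly independent, for suitable rational parameters and rational $w\neq0$.
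\medbreak

For rational parameters, $f(z^{q-p};\vec a,\vec b)$ is an $E$-function and the qualitative theory is complete. Siegel \cite{Siegel} and Shidlovskii \cite{Shidlovskii} proved that the transcendence degree of a system of $E$-functions is preserved by evaluation at a non-zero algebraic point where the system is regular. Beukers \cite{Beukers}, building on work of Andr\'e \cite{Andre}, proved that each individual relation between the values lifts to the functions. See \cite{AF,FR} for recent developments.

For irrational algebraic parameters this theory does not apply. Galochkin \cite{Galochkin81} showed that one then has an $E$-function only in the degenerate case where the irrational parameters cancel in pairs, with $a_i-b_j\in\Z_{\geq0}$. The obstacle lies in the denominators: the common denominator of $k!/(\sqrt2)_k$ for $k\leq n$ grows like a power of $n!$, which is too much for Siegel's method. Osgood \cite{Osgood}, Galochkin \cite{Galochkin76}, Ivankov \cite{Ivankov} and others obtained irrationality and linear independence results for such parameters, mostly with explicit approximants. These hold over $\Q$, over imaginary quadratic fields, or under other restrictions on the degree; see \cite{FN}. To our knowledge, transcendence was not known even for
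$$ \sum_{k\geq0}\frac{1}{(1+\sqrt2)(2+\sqrt2)\cdots(k+\sqrt2)}\qquad\text{or}\qquad\sum_{k\geq0}\frac{1}{(1^2+1)(2^2+1)\cdots(k^2+1)}. $$
\medbreak

We will prove that the theorems of Siegel--Shidlovskii and Beukers hold for all algebraic parameters (Theorem \ref{MAIN}). Any number of series, of different types and with different arguments, may be considered together, and arbitrary $E$-functions may be added.
\medbreak

The main idea is to treat the parameters as variables. We construct one approximant that works for all values of the parameters (Section 2). It is determined by conditions at integer parameters, where the denominators are harmless. A relation between values at one algebraic parameter gives, by contiguity, relations on a whole grid of parameters. If the relation does not lift, this produces a polynomial with small coefficients that has a zero of high order above a positive proportion of the grid (Section 4). An arithmetic zero estimate (Section 3) shows that this proportion must tend to zero. That estimate takes the place of Shidlovskii's lemma.

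Several ingredients come from earlier work. The use of a linear form with indeterminate coefficients, which move along the adjoint system, is taken from Chudnovsky's graded Pad\'e approximation \cite{Chudnovsky}, as developed in \cite{Zudilin,FR}. Binomial polynomials were brought into transcendence theory by Fel'dman (see \cite{FN}). The principle that a polynomial of small height cannot vanish too much at a point of large height underlies Roth's lemma \cite{Roth} and Faltings' product theorem \cite{Faltings}. We combine it with a chain of ideals as in \cite{Philippon,Faltings} and with Canny's perturbation of the Macaulay matrix \cite{Canny}.
\medbreak

In Section 5 we give the applications. We extend the linear independence theorem of \cite{Wolfs} to algebraic parameters, points and coefficients, and we determine exactly when a series of the above kind has an algebraic sum. In particular, both numbers displayed above are transcendental. We also extend Siegel's theorems on Bessel functions from rational to algebraic orders. The Jacobi-like case $p=q$ is not covered, because we need the series to be entire.

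\section{Bessel-like setting with algebraic parameters}

\subsection{System of functions}\label{SYS}

We fix an embedding $\Qb\subset\C$ and write $\theta=z\,d/dz$ and $|\vec k|=\sum_ik_i$. A denominator of some algebraic numbers is a positive integer that multiplies them into algebraic integers. An $E$-function is a series $\sum_k e_kz^k/k!\in\Qb[[z]]$ that satisfies a linear differential equation over $\Qb(z)$, such that the conjugates of $e_k$ and a denominator of $e_0,\dots,e_k$ are at most $C^{k+1}$ in modulus for some $C$.

\begin{defi}
We denote by $\mathcal H$ the $\Qb[z,z^{-1}]$-algebra generated by the $E$-functions, the functions $f(cz^{q-p};\vec a,\vec b)$ as in \eqref{HS} with $c,a_i,b_j\in\Qb$, and the derivatives of these functions.
\end{defi}

Our main result is the following. Its proof will be completed in Section \ref{END}.

\begin{thm}\label{MAIN}
Suppose that $(g_1,\dots,g_r)^T\in\mathcal H^r$ satisfies $Y'=BY$ with $B\in\Qb(z)^{r\times r}$. Let $\alpha\in\Qb\setminus\{0\}$ not be a pole of $B$.
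\begin{itemize}
\item[i)] Let $P\in\Qb[X_1,\dots,X_r]$ be homogeneous with $P(g_1(\alpha),\dots,g_r(\alpha))=0$. Then there exists $\widetilde P\in\Qb[z,X_1,\dots,X_r]$, homogeneous in the $X_i$, such that
$$\widetilde P(z,g_1(z),\dots,g_r(z))\equiv0,\qquad \widetilde P(\alpha,X_1,\dots,X_r)=P(X_1,\dots,X_r).$$
\item[ii)] We have
$$\trdeg_{\Qb}\Qb(g_1(\alpha),\dots,g_r(\alpha))=\trdeg_{\Qb(z)}\Qb(z,g_1,\dots,g_r).$$
\end{itemize}
\end{thm}

We will first set up a convenient system. Let $g(z)=f(w;\vec a,\vec b)$ with $w=cz^{q-p}$, and put $\vartheta=\theta/(q-p)$. Then $(y_0,y)=(1,g)$ is a solution of
\begin{equation}\label{ODE}
 \theta y_0=0,\qquad \mathcal L_{\vec a,\vec b}\,y=y_0\prod_{j=1}^q(b_j-1),\qquad \mathcal L_{\vec a,\vec b}=\prod_{j=1}^q(\vartheta+b_j-1)-w\prod_{i=1}^p(\vartheta+a_i).
\end{equation}
Since $p<q$, this is a system $\theta Y=AY$ for $Y=(y_0,y,\theta y,\dots,\theta^{q-1}y)^T$, in which $A$ is a polynomial in $z$, $\vec a$ and $\vec b$. If $g$ is an $E$-function, then by Andr\'e's theorem \cite{Andre} it satisfies an equation over $\Qb(z)$ whose only finite singularity is at most a regular singularity at $0$. If $q$ is the order of that equation, then $(1,g,\dots,\theta^{q-1}g)^T$ again satisfies a system $\theta Y=AY$ with a polynomial matrix. In both cases we call $(1,g,\dots,\theta^{q-1}g)^T$ a \emph{block}. Every finite subset of $\mathcal H$ lies in the $\Qb[z,z^{-1}]$-span of the components of a tensor product of blocks, where repetitions are allowed.
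\medbreak

Fix such a tensor product, with $m$ components and with at least one hypergeometric block. Let $\K$ be a number field, of degree $d$, that contains all parameters, all Taylor coefficients and the coefficients of the differential equations. In each hypergeometric block, we replace every $b_j$, and every $a_i$ that is not a positive integer, by a new variable. Different occurrences get different variables. Call the variables $\tau=(\tau_1,\dots,\tau_s)$ and the resulting column vector $F(z,\tau)$. The original vector is $F(z,\lambda_{\vec0})$ for some $\lambda_{\vec0}\in\K^s$. We define
$$ \lambda_{\vec k}=\lambda_{\vec 0}+(\pm k_1,\dots,\pm k_s),\qquad \vec k\in\Z_{\geq0}^s, $$
with a plus sign for the variables that replace a $b_j$ and a minus sign for those that replace an $a_i$. The Taylor coefficients of $F$ lie in $\K(\tau)$. They have no poles at the points $\lambda_{\vec k}$ or on $\Z_{\geq1}^s$.

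\begin{lem}\label{CONT}
We have $\theta F=A(z,\tau)F$ with $A\in\K[z,\tau]^{m\times m}$. There are matrices $C_{\vec k}\in\K[z]^{m\times m}$ and a constant $c_0$ with the following properties.
\begin{itemize}
\item[i)] $F(z,\lambda_{\vec0})=C_{\vec k}(z)F(z,\lambda_{\vec k})$ and $\theta C_{\vec k}=A(z,\lambda_{\vec0})C_{\vec k}-C_{\vec k}A(z,\lambda_{\vec k})$.
\item[ii)] Let $n\geq\max\{2,|\vec k|\}$. The entries of $C_{\vec k}(z)$ for $|z|\leq2$, the conjugates of the entries of $C_{\vec k}(1)$, and a denominator of $C_{\vec k}(1)$ are at most $n^{c_0|\vec k|}$ in modulus.
\item[iii)] The components of $F(z,\lambda_{\vec k})$ are at most $e^{c_0(1+|z|+|\vec k|)}$ in modulus.
\end{itemize}
\end{lem}
\begin{proof}
The system for $F$ is the tensor product of the systems of the blocks. From $\vartheta w=w(\vartheta+1)$ we get the operator identities
\begin{align*}
 \mathcal L_{\vec a,\vec b}\,(\vartheta+b_j)&=(\vartheta+b_j-1)\,\mathcal L_{\vec a,\vec b+\vec e_j},\\
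 \mathcal L_{\vec a,\vec b}\,(\vartheta+a_i-1)&=(\vartheta+a_i-1)\,\mathcal L_{\vec a-\vec e_i,\vec b},
\end{align*}
where $\vec e_j$ is the $j$-th unit vector. Hence $(y_0,y)\mapsto(y_0,(\vartheta+b_j)y/b_j)$ maps the solutions of \eqref{ODE} for $(\vec a,\vec b+\vec e_j)$ to solutions for $(\vec a,\vec b)$. The map $(y_0,y)\mapsto(y_0,(\vartheta+a_i-1)y/(a_i-1))$ does the same for $(\vec a-\vec e_i,\vec b)$. Comparing coefficients shows that both maps send the series \eqref{HS} with shifted parameters to $f(w;\vec a,\vec b)$. Let $C_{\vec k}$ be the matrix of a composition of $|\vec k|$ such maps that leads from $\lambda_{\vec k}$ to $\lambda_{\vec0}$. This gives i).

Each of the $|\vec k|$ factors is one of finitely many matrices over $\K[z,\tau]$, evaluated at a point $\lambda_{\vec l}$ with $|\vec l|\leq n$, and divided by a number $b_j+l$ or $a_i-l-1$ with $0\leq l<n$. These numbers are non-zero by our choice of the variables. Their inverses have bounded conjugates and denominators $\BO(n^d)$. This gives ii).

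Finally, $|(a_i-l)_k|/k!\leq2^{|a_i|+l+k}$. Moreover, $k!/|(b_j+l)_k|\leq C^k$ uniformly in $l\geq0$, since $|b_j+i|\geq(i+1)/C$ for all integers $i\geq0$ and a suitable $C$. Together with $\sum_k x^{(q-p)k}/k!^{q-p}\leq e^{(q-p)x}$ for $x\geq0$, this gives iii) for the hypergeometric blocks. For $E$-functions it is clear.
\end{proof}

\subsection{Type I polynomials}

We will measure polynomials in $z$ and $\tau$ by their coefficients in the basis
\begin{equation}\label{BASIS}
 \frac{z^l}{l!}\binom{\tau}{\vec m}=\frac{z^l}{l!}\binom{\tau_1}{m_1}\cdots\binom{\tau_s}{m_s}.
\end{equation}
Let $\mathcal R$ be the set of polynomials in $\K[z,\tau]$ for which these coefficients are algebraic integers.

\begin{defi}
Let $N\geq1$. A polynomial $Q\in\K[z,\tau]$ has \emph{size at most $N$} if its total degree is at most $N$ and there is a positive integer $\delta\leq e^N$ such that $\delta Q\in\mathcal R$ and all conjugates of the coefficients of $\delta Q$ in the basis \eqref{BASIS} are at most $e^N$ in modulus.
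\end{defi}

\begin{lem}\label{SIZE}
The set $\mathcal R$ is a ring. If $Q_1$ and $Q_2$ have size at most $N$, then
\begin{itemize}
\item[i)] $Q_1+Q_2$, $Q_1Q_2$ and $\partial_{\tau_i}Q_1$ have size $\BO(N)$,
\item[ii)] all derivatives $\partial_z^iQ_1$ have size at most $N$, with the same $\delta$,
\item[iii)] $Q_1$ and its conjugates are bounded by $e^{\BO(N+\rho)}$ for $|z|,|\tau_1|,\dots,|\tau_s|\leq\rho$.
\end{itemize}
\end{lem}
\begin{proof}
We have $\frac{z^k}{k!}\frac{z^l}{l!}=\binom{k+l}{k}\frac{z^{k+l}}{(k+l)!}$ and
$$ \binom tk\binom tl=\sum_{j}\frac{(k+l-j)!}{j!\,(k-j)!\,(l-j)!}\binom t{k+l-j},\qquad \frac{d}{dt}\binom tk=\sum_{j=1}^k\frac{(-1)^{j-1}}{j}\binom t{k-j}. $$
The multinomial coefficients are at most $3^{k+l}$, and $\lcm(1,\dots,k)=e^{\BO(k)}$. This proves the first claim and i). Part ii) is clear. Part iii) follows from $|z^l/l!|\leq e^{|z|}$ and $|\binom tk|\leq2^{|t|+k}$.
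\end{proof}

Let $x=(x_1,\dots,x_m)$ be a row vector of further variables. We will now construct a type~I approximation to the powers of the linear form $xF(z,\tau)$. The point is that its degree in $z$ and in $\tau$ is an arbitrarily small fraction of the order of vanishing, while its size is only linear in that order.

\begin{prop}\label{TYPEI}
Let $0<\eps<1$. There is an integer $D\geq1$ such that for every $n\geq1$ there are $P_0,\dots,P_D\in\Q[z,\tau,x]$, not all zero, with
\begin{equation}\label{HP}
 \sum_{l=0}^DP_l(z,\tau,x)\,\big(xF(z,\tau)\big)^l=\BO(z^n),\quad z\to0,
\end{equation}
identically in $\tau$ and $x$. They have degree at most $L=\lfloor\eps n\rfloor$ in each of $z,\tau_1,\dots,\tau_s$ and total degree at most $D$ in $x$. The coefficient of each monomial in $x$ lies in $\mathcal R$ and has size $\BO(n)$, where the constant may depend on $\eps$.
\end{prop}
\begin{proof}
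We take the coefficients of the $P_l$, with respect to the basis \eqref{BASIS} and the monomials in $x$, as unknown integers. There are at least $D\binom{D+m}{m}(\eps n)^{s+1}$ of them. Condition \eqref{HP} asks for the vanishing of $n\binom{2D+m}{m}\leq2^mn\binom{D+m}{m}$ rational functions of $\tau$.

We first bound the degrees of these functions. Consider a Taylor coefficient of order less than $n$ of a product of at most $D$ components of $F$. A variable $\tau_i$ belongs to only one block. It therefore enters each term of this coefficient through a product $(\tau_i)_{k_1}\cdots(\tau_i)_{k_D}$, or through its inverse, where $k_1\geq\dots\geq k_D\geq0$ and $\sum_jk_j<n$. Such a product has degree less than $n$. Since $k_j\leq n/j$, it divides
$$ \prod_{j=1}^D(\tau_i)_{\lfloor n/j\rfloor}, $$
which has degree at most $(1+\log D)n$. After clearing denominators, our rational functions thus become polynomials of degree at most $(2+\log D)n$ in each $\tau_i$. It is then enough to make them vanish on $\{1,\dots,n_1\}^s$, where $n_1=\lfloor(3+\log D)n\rfloor$.

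At such a point, all parameters are positive integers that are $\BO(n)$. For a hypergeometric block, with $\kappa=q-p$, the coefficient of $z^{\kappa k}/(\kappa k)!$ in $\theta^hg$ is
$$ (\kappa k)^hc^k\,\frac{(\kappa k)!}{k!^\kappa}\prod_{i=1}^p\binom{a_i+k-1}{k}\prod_{j=1}^q\binom{b_j+k-1}{k}^{-1}. $$
Recall that $\binom Nk$ divides $\lcm(1,\dots,N)$. Hence these coefficients, for $\kappa k<n$, have conjugates and a common denominator bounded by $e^{\BO(n)}$. The same holds for $E$-functions by definition, and for products of a bounded number of such series by Lemma \ref{SIZE}. After clearing denominators and expanding in an integral basis of $\K$, we are left with at most
$$ 2^md\binom{D+m}{m}(3+\log D)^s\,n^{s+1} $$
linear equations with integer coefficients bounded by $e^{\BO(n)}$. Choose $D$ such that $D\eps^{s+1}\geq2^{m+1}d(3+\log D)^s$. Siegel's lemma states that at most $U/2$ homogeneous linear equations in $U$ unknowns, with integer coefficients bounded by $H\geq 1$, have a non-zero integer solution bounded by $UH$. This gives the required polynomials.
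\end{proof}

\section{Multiple zeros on a grid}

In this section we will prove the zero estimate below. The grid in it is arbitrary, and the arithmetic input is only the size of the polynomial.

\begin{thm}\label{ZERO}
Let $0<\eta<1$ and let $N\geq2$ be an integer. Suppose that $Q\in\K[z,\tau]$ has size at most $N$ and that $\Lambda=\Lambda_1\times\dots\times\Lambda_s\subset\C^s$ with $|\Lambda_i|\leq N$ for all $i$. Then
$$ \#\{\lambda\in\Lambda\mid \eta N\leq\ord_{z=1}Q(z,\lambda)<\infty\}=\BO\left(\frac{N^s}{\log N}\right), $$
where the constant depends only on $\K$, $s$ and $\eta$.
\end{thm}

A bound on the degree alone cannot give this, as the example $(z-1)^N+\binom{\tau_1}{N}$ shows. That polynomial has size of order $N\log N$.

\subsection{Isolated zeros}

We start by improving B\'ezout's bound by a factor $\log N$ for zeros on the hyperplane $z=1$. The multiplicity of an isolated common zero of some polynomials is the dimension of its local algebra.

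\begin{lem}\label{ISO}
Let $0\leq r\leq s$ and let $\xi\in\C^{s-r}$ have algebraically independent entries. Suppose that $Q_0,\dots,Q_r\in\K[z,\tau]$ have size at most $N$, where $N\geq2$. Then the isolated common zeros in $\C^{r+1}$ of the polynomials $Q_i(z,\tau_1,\dots,\tau_r,\xi)$ that lie on $z=1$ have total multiplicity $\BO(N^{r+1}/\log N)$.
\end{lem}
\begin{proof}
We may assume that $N\geq3$ is an integer, that $Q_i\in\mathcal R$ and that $\deg Q_i<N$. Write $\tau=(\tau',\tau'')$ with $\tau'=(\tau_1,\dots,\tau_r)$. For a new variable $u$, put
$$ Q_0^u=Q_0+u,\qquad Q_i^u=Q_i+u\binom{\tau_i}{N},\quad 1\leq i\leq r. $$
To every $\vec m\in\Z_{\geq0}^r$ with $|\vec m|\leq(r+1)N$ we attach a polynomial. If all $m_i<N$, we take $\binom{\tau'}{\vec m}Q_0^u$. Otherwise we take $\binom{\tau'}{\vec m-N\vec e_i}Q_i^u$, where $i$ is the first index with $m_i\geq N$. These polynomials have degree at most $(r+1)N$ in $\tau'$. Their coefficients in the basis $\binom{\tau'}{\vec m}$, $|\vec m|\leq(r+1)N$, form the columns of a square matrix $M_0+uM_1$ of order $S=\BO(N^r)$. By Lemma \ref{SIZE}, the entries of $M_0$ and $M_1$ are polynomials in $(z,\tau'')$ that lie in $\mathcal R$ and have size $\BO(N)$. Their degree is less than $N$.

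The matrix $M_1$ is constant. It is invertible, because its column $\vec m$ represents a polynomial whose part of highest degree is a non-zero multiple of $\tau_1^{m_1}\cdots\tau_r^{m_r}$. Hence, for some $\sigma\geq 0$,
$$ \det(M_0+uM_1)=u^\sigma\Delta(z,\tau'')+\BO(u^{\sigma+1}),\qquad 0\neq\Delta\in\mathcal R. $$
Let $(z-1)^\omega$ be the exact power of $z-1$ that divides $\Delta$. By the assumption on $\xi$, we have $\omega=\ord_{z=1}\Delta(z,\xi)$. Let $\mu$ be the total multiplicity that we want to bound. We will show that $\mu\leq\omega$ and that $\omega=\BO(NS/\log N)$.
\smallbreak

For the first claim, set $\tau''=\xi$. Take a closed disk around $1$ that contains no other zero of $\Delta(z,\xi)$, and let $u\neq0$ be small. By Rouch\'e's theorem, $\det(M_0+uM_1)$ has exactly $\omega$ zeros in the disk. The multiplicity of an isolated zero of $r+1$ functions in $r+1$ variables is conserved under perturbation. So $Q_0^u,\dots,Q_r^u$ have isolated common zeros of total multiplicity $\mu$ whose $z$-coordinates lie in the disk. Let $\mathcal A$ be the product of their local algebras. It is a quotient of $\C[z,\tau']$ of dimension $\mu$.

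In $\mathcal A$, the equation $Q_i^u=0$ expresses $\tau_i^N$ by terms of lower degree in $\tau'$. Thus $\mathcal A$ is generated over $\C[z]$ by the monomials in $\tau'$ with all exponents less than $N$. The polynomials that define the columns of $M_0+uM_1$ vanish in $\mathcal A$. Therefore the $\C[z]$-module $\mathcal A$ is a quotient of the cokernel of $M_0+uM_1$. It follows that the characteristic polynomial of $z$ on $\mathcal A$ divides $\det(M_0+uM_1)$, so that $\mu\leq\omega$.
\smallbreak

For the second claim, choose a monomial $(\tau'')^{\vec m}$ of maximal total degree in $\Delta$. Its coefficient has the form
$$ \Delta_0(z)=z^l(1-z)^\omega\Delta_1(z),\qquad \Delta_1\in\K[z],\quad \gamma=\Delta_1(0)\neq0, $$
where $l+|\vec m|\leq NS$. Since $\Delta\in\mathcal R$, the number $\gamma\, l!\prod_im_i!$ is an algebraic integer. On the other hand, the entries of the matrix have degree less than $N$, so their coefficients with respect to the monomials are integral at all primes $\ell>N$. The same then holds for $\gamma$. The exponent of $\ell$ in $k!$ is at most $k/(\ell-1)$, and $\sum_{\ell\leq N}(\log\ell)/(\ell-1)=\log N+\BO(1)$ by Mertens' theorem. Hence $\gamma$ has a denominator
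$$ \delta\leq\prod_{\ell\leq N}\ell^{(l+|\vec m|)/(\ell-1)}\leq N^{l+|\vec m|}e^{\BO(NS)}. $$
If $|u|=1$ and all other variables have modulus $N$, then the determinant is bounded by $S!\,e^{\BO(NS)}=e^{\BO(NS)}$. Cauchy's inequality gives $|\Delta_0(z)|\leq N^{-|\vec m|}e^{\BO(NS)}$ for $|z|=N$. The maximum principle for $\Delta_1$ then gives
$$ |\gamma|\leq N^{-l-|\vec m|}(N-1)^{-\omega}e^{\BO(NS)}. $$
The same argument applies to every conjugate of $\gamma$. As $\delta\gamma$ is a non-zero algebraic integer, we get $(N-1)^\omega\leq e^{\BO(NS)}$, which is the second claim.
\end{proof}

\subsection{Components of higher dimension}

Let $W\subset\C^{s+1}$ be an irreducible variety of dimension $t$, and let $J$ be a set of $t$ of the coordinates $z,\tau_1,\dots,\tau_s$. We write $d_J(W)$ for the number of points in a generic fiber of the projection $W\to\C^J$. This number is zero if the projection is not dominant.

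\begin{lem}\label{GRID}
Let $\Lambda$ be as in Theorem \ref{ZERO}. Then $W$ contains at most $N^t\sum_Jd_J(W)$ points of $\{1\}\times\Lambda$. If $z$ is not constant on $W$, it contains at most $N^{t-1}\sum_Jd_J(W)$ such points.
\end{lem}
\begin{proof}
The case $t=0$ is clear. Otherwise, choose a coordinate $y$ that is not constant on $W$, taking $y=z$ if possible. The components $W'$ of a slice $W\cap\{y=c\}$ have dimension $t-1$. We have $d_{J'}(W')=0$ if $y\in J'$, and
$$ \sum_{W'}d_{J'}(W')\leq d_{J'\cup\{y\}}(W) $$
if $y\notin J'$. Indeed, a map $W\to\C^t$ is open near an isolated point of a fiber, so no fiber has more isolated points than a generic one. We need at most $N$ slices, and only one if $y=z$. The result follows by induction on $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ZERO}]
We may assume that $Q\neq0$ and that $h=\lfloor\eta N/(s+2)\rfloor\geq1$. For $0\leq j\leq s+1$, let $I_j\subset\Qb[z,\tau]$ be the ideal generated by $\partial_z^iQ$, $0\leq i\leq jh$, and let $Z_j\subset\C^{s+1}$ be its zero set.

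Suppose that $\eta N\leq\ord_{z=1}Q(z,\lambda)<\infty$. Then $(1,\lambda)\in Z_{s+1}$. The local dimensions of $Z_0\supset\dots\supset Z_{s+1}$ at this point lie between $0$ and $s$, so two consecutive ones are equal. Hence $(1,\lambda)$ lies on a common irreducible component $W$ of some $Z_j$ and $Z_{j+1}$. Let $\mathfrak p$ be the prime ideal of $W$. It is not stable under $\partial_z$, since otherwise all $\partial_z^iQ$ would vanish at $(1,\lambda)$. Take $G\in\mathfrak p$ with $\partial_zG\notin\mathfrak p$. In the local ring $O_W=\Qb[z,\tau]_{\mathfrak p}$ we have
$$ \partial_z^h(I_jO_W)\subset I_{j+1}O_W\subset\mathfrak pO_W,\qquad \partial_z^h(G^h)\equiv h!\,(\partial_zG)^h\not\equiv0\pmod{\mathfrak pO_W}. $$
Thus $\mathfrak p^h\not\subset I_jO_W$, and so $O_W/I_jO_W$ has length at least $h$.
\smallbreak

Now fix $j$, a dimension $t\leq s$ and a set $J$ of $t$ coordinates, and put $r=s-t$. Let $\mathcal W$ be the set of the components of dimension $t$ that were obtained above for this $j$. By Lemma \ref{GRID}, it suffices to prove that
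\begin{equation}\label{DEG}
 \sum_{W\in\mathcal W}d_J(W)=\BO(N^r),\qquad \sum_{W\in\mathcal W,\ W\subset\{z=1\}}d_J(W)=\BO\left(\frac{N^r}{\log N}\right).
\end{equation}
Give the coordinates in $J$ algebraically independent values $\xi$. This defines a slice $\C^{r+1}$, which is obtained from the generic fiber of the projection to $\C^J$ by the field extension $\Qb(\xi)\subset\C$. Since we are in characteristic zero, each $W\in\mathcal W$ contributes $d_J(W)$ isolated zeros of $I_j$ in the slice, each with multiplicity equal to the length of $O_W/I_jO_W$. Different components contribute different points. We call these the marked points.

We claim that there are combinations $Q_0,\dots,Q_r$ of the generators of $I_j$, with integer coefficients between $0$ and $N^r$, for which the marked points are still isolated common zeros in the slice. Let $0\leq i\leq r$. Suppose that $Q_0,\dots,Q_{i-1}$ have been chosen so that the components of their zero set through the marked points have dimension $r+1-i$. By B\'ezout's inequality, there are at most $N^i$ such components. None of them lies in $Z_j$, so the combinations that vanish on a given one form a proper subspace. A union of at most $N^i$ proper subspaces cannot contain all vectors with entries in $\{0,\dots,N^i\}$. This allows us to choose $Q_i$ and proves the claim.

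The $Q_i$ have degree at most $N$ and size $\BO(N)$, by Lemma \ref{SIZE} ii). Since they lie in $I_j$, each marked point has multiplicity at least $h$ as a common zero of the $Q_i$. By B\'ezout's inequality the total multiplicity is at most $N^{r+1}$, which gives the first bound in \eqref{DEG}. The second sum is zero if $z\in J$. If $z\notin J$, the second bound follows from Lemma \ref{ISO}.
\end{proof}

\section{Relations between the values}

\subsection{Linear relations}

We keep the vector $F$ of Section \ref{SYS} and abbreviate $F(z)=F(z,\lambda_{\vec0})$. This subsection is devoted to the following special case of Theorem \ref{MAIN}.

\begin{prop}\label{LIN}
Let $v\in\Qb^m$ be a row vector with $vF(1)=0$. Then there is a row vector $\rho\in\Qb[z]^m$ with $\rho(z)F(z)\equiv0$ and $\rho(1)=v$.
\end{prop}

We argue by contradiction and \emph{assume until the end of this subsection that no such $\rho$ exists}. Then there is none in $\C[z]^m$ either, since we could apply a $\Qb$-linear projection $\C\to\Qb$ to its coefficients. We enlarge $\K$ so that $v\in\K^m$.

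The adjoint system at the parameter $\tau$ is $\theta x=-xA(z,\tau)$. Along its solutions, $\theta$ acts on polynomials in $(z,x)$ as the derivation
$$ \mathcal D=\theta-\sum_{j=1}^m\big(xA(z,\tau)\big)_j\,\partial_{x_j}. $$
Let $\Phi(z)$, $|z-1|<1$, be the fundamental matrix with $\theta\Phi=-\Phi A(z,\lambda_{\vec0})$ and $\Phi(1)=I$. Then $\Phi(z)F(z)=F(1)$. By Lemma \ref{CONT} i), the rows of $\Phi C_{\vec k}$ solve the adjoint system at $\lambda_{\vec k}$, and
\begin{equation}\label{CONST}
 \Phi(z)C_{\vec k}(z)F(z,\lambda_{\vec k})=F(1).
\end{equation}
Our assumption will be used only through the next lemma.

\begin{lem}\label{ARC}
There is a row vector $v(t)$, holomorphic near $t=0$ and with $v(0)=v$, such that
\begin{itemize}
\item[i)] if $G\in\C[z,x]$ and $G(z,v\Phi(z))\equiv0$, then $G(z,v(t)\Phi(z))\equiv0$,
\item[ii)] the function $\psi(t)=v(t)F(1)$ does not vanish identically.
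\end{itemize}
\end{lem}
\begin{proof}
The polynomials $G$ in i) form a prime ideal, which is stable under $\mathcal D$ (at $\tau=\lambda_{\vec0}$). Its zero set $V$ is irreducible, contains $(1,v)$, and does not lie in $z=1$. Hence $V$ contains an irreducible algebraic curve $\Gamma$ through $(1,v)$ on which $z$ is not constant. Parametrize a branch of $\Gamma$ at $(1,v)$ by $(1+t^\mu,x(t))$ and put $v(t)=x(t)\Phi(1+t^\mu)^{-1}$. For fixed $t$, the solution $v(t)\Phi(z)$ passes through a point of $V$. All $\mathcal D^iG$ vanish at that point, which proves i).

Suppose that $\psi\equiv0$. Since $\psi(t)=x(t)F(1+t^\mu)$ and $F$ is entire, $xF(z)$ then vanishes on all of $\Gamma$. The relations $\{\rho\in\C[z]^m\mid\rho F\equiv0\}$ form a direct summand of $\C[z]^m$, because the quotient is torsion-free. Choose a basis $\rho_1,\dots,\rho_m$ of $\C[z]^m$ whose first $h$ elements span the relations. The functions $\rho_iF$ with $i>h$ are then linearly independent over $\C(z)$. On $\Gamma$ we can write $x=\sum_i\phi_i\rho_i(z)$ with regular functions $\phi_i$, and $\sum_{i>h}\phi_i\,\rho_iF=0$. Multiply this by any $\phi\in\C(\Gamma)$ and sum over the fibers of $z$. We obtain $\sum_{i>h}\Tr(\phi\phi_i)\,\rho_iF=0$, where $\Tr$ is the trace to $\C(z)$. So all these traces vanish, and therefore $\phi_i=0$ for $i>h$. But then $\rho=\sum_{i\leq h}\phi_i(1,v)\rho_i$ is a relation with $\rho(1)=v$, contrary to our assumption.
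\end{proof}

Let $0<\eps<1/s$; it will be fixed below. For large $n$, take $D$, $L$ and $P_0,\dots,P_D$ from Proposition \ref{TYPEI}, and put $K=\lfloor L/D\rfloor$. We will consider the $K^s$ multi-indices $\vec k\in\{0,\dots,K-1\}^s$. They satisfy $D|\vec k|\leq sL\leq n$. In what follows, the constants in $\BO(\cdot)$ may depend on $\eps$ and $D$, but not on $n$ or $\vec k$. The constants $c_1$ and $c_2$ are also independent of $\eps$ and $D$.

\begin{lem}\label{APPROX}
(Approximation quality) For at least $K^s/2$ of the multi-indices $\vec k$, there is a polynomial $G=\partial_\tau^{\vec\imath}\,\partial_x^{\vec\jmath}P_l$, with $|\vec\imath\,|\leq4sD$ and $|\vec\jmath\,|,l\leq D$, for which
$$ y_{\vec k}(z)=G\big(z,\lambda_{\vec k},v\Phi(z)C_{\vec k}(z)\big) $$
is not identically zero and satisfies $|y_{\vec k}(z)|\leq n^{-n+c_1L}e^{\BO(n)}$ for $|z-1|\leq1/2$.
\end{lem}
\begin{proof}
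The multiplicities of a non-zero polynomial of total degree $N$ at the points of $\{0,\dots,K-1\}^s$ add up to at most $NK^{s-1}$, see \cite{DKSS}. We apply this to a non-zero coefficient of some $P_l$ with respect to $(z,x)$, which has degree at most $sL\leq2sDK$ in $\tau$. It follows that its multiplicity at $\lambda_{\vec k}$ is at most $4sD$ for at least half of the $\vec k$. Fix such a $\vec k$. Choose $\vec\imath$, with $|\vec\imath\,|$ minimal, such that the polynomials $\widehat P_l(z,x)=(\partial_\tau^{\vec\imath}P_l)(z,\lambda_{\vec k},x)$ are not all zero. Then $|\vec\imath\,|\leq4sD$. Differentiating \eqref{HP} and using the minimality of $|\vec\imath\,|$, we find
$$ R(z,x):=\sum_{l=0}^D\widehat P_l(z,x)\big(xF(z,\lambda_{\vec k})\big)^l=\BO(z^n),\quad z\to0. $$
This is a polynomial of degree at most $2D$ in $x$, with entire coefficients. By Lemmas \ref{CONT} iii) and \ref{SIZE}, the coefficients are bounded by $e^{\BO(n)}$ on $|z|=n$. By the Schwarz lemma, they are bounded by $n^{-n}e^{\BO(n)}$ on $|z|\leq2$.

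Call a polynomial in $(z,x)$ \emph{null} if it vanishes identically for $x=v\Phi(z)C_{\vec k}(z)$. As $C_{\vec k}$ is a polynomial matrix, Lemma \ref{ARC} i) shows that a null polynomial also vanishes for
$$ x=X(z,t):=v(t)\Phi(z)C_{\vec k}(z). $$
Some $x$-derivative of some $\widehat P_l$ is a non-zero polynomial in $z$ alone, and hence is not null. Choose $\vec\jmath$, with $|\vec\jmath\,|$ minimal, such that $\partial_x^{\vec\jmath}\widehat P_l$ is not null for some $l$, and take the smallest such $l$. This defines $G$, and $y_{\vec k}\not\equiv0$. By \eqref{CONST} we have $X(z,t)F(z,\lambda_{\vec k})=\psi(t)$. Leibniz' rule and the two minimality conditions therefore give
$$ \psi(t)^{-l}\,(\partial_x^{\vec\jmath}R)(z,X(z,t))=\sum_{h=l}^D(\partial_x^{\vec\jmath}\widehat P_h)(z,X(z,t))\,\psi(t)^{h-l}. $$
The right-hand side is holomorphic in $t$. Its value at $t=0$ is $y_{\vec k}(z)$, because $\psi(0)=vF(1)=0$. By Lemma \ref{ARC} ii), there is a small circle $|t|=t_0$, independent of $n$ and $\vec k$, on which $\psi$ has no zeros. On this circle $X(z,t)=\BO(n^{c_0|\vec k|})$, so the left-hand side is at most $n^{-n+2Dc_0|\vec k|}e^{\BO(n)}$. The maximum principle gives the result with $c_1=2sc_0$.
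\end{proof}

\begin{lem}\label{DIOPH}
(Diophantine quality) For $0\leq h\leq L$, the number $(\theta^hy_{\vec k})(1)$ lies in $\K$. Its conjugates and a denominator of it are at most $n^{c_2L}e^{\BO(n)}$ in modulus.
\end{lem}
\begin{proof}
We have $(\theta^hy_{\vec k})(1)=(\mathcal D^hG)(1,\lambda_{\vec k},vC_{\vec k}(1))$. The polynomials $L!^{s+1}P_l$ have integer coefficients with respect to the monomials, and hence so does $L!^{s+1}G$. Thus the coefficients of $G(z,\lambda_{\vec k},x)\in\K[z,x]$ have a denominator at most $n^{(s+1)L}e^{\BO(n)}$. Their conjugates are bounded by $e^{\BO(n)}$, by Lemma \ref{SIZE} and Cauchy's inequality.

An application of $\mathcal D$, at $\tau=\lambda_{\vec k}$, does not raise the degree in $x$ and raises the degree in $z$ by $\BO(1)$. It multiplies the denominator by a constant. It multiplies the bound on the conjugates of the coefficients by $\BO(n^c)$, where $c=\max\{1,\deg_\tau A\}$. After at most $L$ applications, we substitute $z=1$ and $x=vC_{\vec k}(1)$. By Lemma \ref{CONT} ii), this multiplies both bounds by at most $n^{c_0D|\vec k|}e^{\BO(n)}$. We can therefore take $c_2=s+1+c+sc_0$.
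\end{proof}

\begin{proof}[Proof of Proposition \ref{LIN}]
Fix $\eps$ such that $(c_1+1+2dc_2)\eps<1$, and let $\vec k$ and $G$ be as in Lemma \ref{APPROX}. Cauchy's inequality in the variable $\log z$ gives
$$ |(\theta^hy_{\vec k})(1)|\leq n^{-n+(c_1+1)L}e^{\BO(n)},\qquad 0\leq h\leq L. $$
If we multiply $(\theta^hy_{\vec k})(1)$ by the denominator from Lemma \ref{DIOPH}, we get an algebraic integer whose norm is at most $n^{-n+(c_1+1+2dc_2)L}e^{\BO(n)}$ in modulus. For large $n$ this is less than $1$, so the number is zero. Hence
\begin{equation}\label{ORD}
 L<\ord_{z=1}y_{\vec k}<\infty.
\end{equation}

We will now eliminate $x$. Put $M=\binom{D+m}{m}$. Let $\mathcal G(z,\tau)$ be the $M\times M$ matrix whose rows are the coefficients of $G,\mathcal DG,\dots,\mathcal D^{M-1}G$ as polynomials in $x$. By Lemma \ref{SIZE}, all minors of $\mathcal G$ have size $\BO(n)$.

Let $\Phi_{\vec k}$ be a fundamental matrix near $z=1$ of the adjoint system at $\lambda_{\vec k}$. The substitution $x\mapsto x\Phi_{\vec k}(z)$ acts on the polynomials of degree at most $D$ in $x$ by a matrix that is holomorphic and invertible near $z=1$, and it turns $\mathcal D$ into $\theta$. Let $E$ be the $\C$-span of the coefficients of $G(z,\lambda_{\vec k},x\Phi_{\vec k}(z))$ with respect to $x$, and let $r=\dim E\leq M$. Since $v\Phi C_{\vec k}$ is a constant row vector times $\Phi_{\vec k}$, we have $y_{\vec k}\in E$. So $E$ has a basis $y_1,\dots,y_r$ with $y_1=y_{\vec k}$. It follows that the first $r$ rows of $\mathcal G(z,\lambda_{\vec k})$ form a matrix
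$$ \big(\,W(z)\ \big|\ 0\,\big)\,H(z),\qquad W=\big(\theta^{i-1}y_j\big)_{i,j=1}^r, $$
where $H$ is holomorphic and invertible near $z=1$. The Wronskian $\det W$ is not identically zero. By \eqref{ORD}, it vanishes to order at least $L-M$ at $z=1$. Every $r\times r$ minor of these rows is a holomorphic multiple of $\det W$, and at least one of them is non-zero. So some minor $Q(z,\tau)$ of $\mathcal G$ satisfies
$$ L-M\leq\ord_{z=1}Q(z,\lambda_{\vec k})<\infty. $$

The number of possibilities for $G$ and $Q$ is bounded independently of $n$. All these $Q$ have size at most $N$, where $N$ is a fixed multiple of $n$, and $L-M\geq\eta N$ for a fixed $\eta>0$. The points $\lambda_{\vec k}$ form a grid with sides of length $K\leq N$. Theorem \ref{ZERO} therefore gives
$$ K^s/2=\BO(n^s/\log n). $$
This is impossible for large $n$, since $K\sim\eps n/D$.
\end{proof}

\subsection{Algebraic relations}\label{END}

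The general case now follows formally, because $\mathcal H$ is closed under products. As in \cite{Andre,Beukers}, the point is to divide by $z-\alpha$.

\begin{proof}[Proof of Theorem \ref{MAIN}]
The algebra $\mathcal H$ is stable under $z\mapsto\alpha z$, so we may assume that $\alpha=1$. Let $O$ be the ring of functions in $\Qb(z)$ without a pole at $1$. Let $\mathcal N$ be the $O$-module spanned by the monomials of degree $\deg P$ in $g_1,\dots,g_r$. Choose a tensor product of blocks $F$ whose components span an $O$-module $\mathcal M\supset\mathcal N$. Both modules are stable under $d/dz$.

We claim that $\mathcal M/\mathcal N$ is torsion-free. Its torsion submodule is finitely generated and stable under $d/dz$. Suppose that it is annihilated by $(z-1)^h$ with $h\geq1$. Differentiating $(z-1)^hy=0$ for a torsion element $y$ gives $h(z-1)^{h-1}y=0$. So it is also annihilated by $(z-1)^{h-1}$, and the claim follows by induction.

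Write $g=P(g_1,\dots,g_r)\in\mathcal N$ as $g=\beta F$ with $\beta\in O^m$. Then $\beta(1)F(1)=0$. Proposition \ref{LIN} provides a relation $\rho$ with $\rho(1)=\beta(1)$, so that $g=(\beta-\rho)F\in(z-1)\mathcal M$. By the claim, $g\in(z-1)\mathcal N$. This means that $P-(z-1)P_1$ vanishes at $(g_1,\dots,g_r)$ for some form $P_1$ over $O$ of the same degree as $P$. We obtain $\widetilde P$ by multiplying by a common denominator that takes the value $1$ at $z=1$. This proves i).

By i), applied to $(1,g_1,\dots,g_r)$, evaluation at $1$ induces an isomorphism
$$ \Qb[z,g_1,\dots,g_r]/(z-1)\cong\Qb[g_1(1),\dots,g_r(1)]. $$
Part ii) then follows from Krull's principal ideal theorem.
\end{proof}

\section{Applications}

\subsection{Hypergeometric sums}

We will first determine the linear relations for a single series.

\begin{thm}\label{INDEP}
Let $p<q$ and let $a_1,\dots,a_p,b_1,\dots,b_q\in\Qb\setminus\Z_{\leq0}$ satisfy $a_i-b_j\notin\Z_{\geq0}$ for all $i,j$. Let $w\in\Qb\setminus\{0\}$. Then $1$ and the numbers
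$$ \sum_{k\geq0}k^j\,\frac{(\vec a)_k}{(\vec b)_k}\,w^k,\qquad j=0,\dots,q-1, $$
are linearly independent over $\Qb$. In particular, these $q$ numbers are transcendental.
\end{thm}
\begin{proof}
By Theorem \ref{MAIN} i), it suffices to show that the components of the block of $f(wz^{q-p};\vec a,\vec b)$ are linearly independent over $\C[z]$. After splitting a relation according to the exponents of $z$ modulo $q-p$, we may work with $f=f(z;\vec a,\vec b)$ instead. A non-trivial relation, divided by a suitable power of $z$, says that $\sum_{l\geq0}z^lR_l(\theta)f$ is a Laurent polynomial, where $\deg R_l<q$ and $R_0\neq0$. Put
\begin{equation}\label{UV}
 U(k)=\prod_{i=1}^p(k+a_i),\qquad V(k)=\prod_{j=1}^q(k+b_j).
\end{equation}
The coefficients of $z^k$ for large $k$ give the identity of rational functions
$$ R_0(k)+\sum_{l\geq1}R_l(k-l)\prod_{h=1}^l\frac{V(k-h)}{U(k-h)}=0. $$
By assumption, $V(k-1)$ is coprime to $U(k-h)$ for all $h\geq1$. Hence $V(k-1)$ divides $R_0$, which contradicts $\deg R_0<q$.
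\end{proof}

With parameters $\vec a+1$ and $\vec b+2$, the $q$ numbers above span the same space as the constants considered in \cite[Section 5.2]{Wolfs}. The case $p=0$ shows that
$$ \sum_{k\geq0}\frac1{P(1)P(2)\cdots P(k)} $$
is transcendental for every non-constant $P\in\Qb[X]$ without positive integer roots. This includes the two examples in the introduction. Without conditions on the parameters, we have the following criterion.

\begin{cor}\label{GOSPER}
Let $(t_k)_{k\geq0}$ be non-zero algebraic numbers such that $t_{k+1}/t_k$ is a rational function of $k$ that tends to $0$ as $k\to\infty$. Then $\sum_{k\geq0}t_k$ is algebraic if and only if there exists $S\in\Qb(k)$ such that
$$ t_k=S(k+1)t_{k+1}-S(k)t_k $$
for all large $k$.
\end{cor}
\begin{proof}
The condition is clearly sufficient. For the converse, note that the rational function has algebraic coefficients, and write it in Gosper's normal form \cite{Gosper}:
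$$ \frac{t_{k+1}}{t_k}=w\,\frac{U(k)}{V(k)}\,\frac{R(k+1)}{R(k)}. $$
Here $R\in\Qb[k]$, and $U,V$ are as in \eqref{UV} with $p<q$ and $a_i-b_j\notin\Z_{\geq0}$. After dropping finitely many terms, shifting $k$ and rescaling $R$, we have $a_i,b_j\notin\Z_{\leq0}$ and $t_k=R(k)h_k$, where $h_k=w^k(\vec a)_k/(\vec b)_k$. The map $T\mapsto wU(k)T(k+1)-V(k-1)T(k)$ raises the degree of every non-zero polynomial by exactly $q$. Hence $R$ is the sum of the image of some $T\in\Qb[k]$ and a polynomial $R_0$ with $\deg R_0<q$. This gives
$$ t_k=R_0(k)h_k+V(k)T(k+1)h_{k+1}-V(k-1)T(k)h_k. $$
If $\sum_kt_k$ is algebraic, then so is $\sum_kR_0(k)h_k$, and Theorem \ref{INDEP} forces $R_0=0$. We can then take $S(k)=V(k-1)T(k)/R(k)$.
\end{proof}

Gosper's algorithm \cite{Gosper} decides whether such an $S$ exists. It therefore decides whether the sum is transcendental.

\subsection{Bessel functions}

For $\nu\notin\Z_{<0}$, consider the normalized Bessel function
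$$ g_\nu(z)=\Gamma(\nu+1)(z/2)^{-\nu}J_\nu(z)=\sum_{k\geq0}\frac{(-z^2/4)^k}{k!\,(\nu+1)_k}. $$
For rational $\nu$, the statements below go back to Siegel \cite{Siegel}. For integer orders, part ii) is known as Bourget's hypothesis, see \cite[Section 15.28]{Watson}.

\begin{thm}\label{BESSEL}
Let $\nu\in\Qb\setminus\Z_{<0}$ and $\alpha\in\Qb\setminus\{0\}$.
\begin{itemize}
\item[i)] We have $J_\nu(\alpha)\neq0$, and $J_\nu'(\alpha)/J_\nu(\alpha)$ is transcendental. In particular, all non-zero zeros of $J_\nu$ and of $J_\nu'$ are transcendental.
\item[ii)] For every integer $h\geq1$, the functions $J_\nu$ and $J_{\nu+h}$ have no common zero other than $0$.
\item[iii)] If $\nu-1/2\notin\Z$, then $g_\nu(\alpha)$ and $g_\nu'(\alpha)$ are algebraically independent.
\end{itemize}
\end{thm}
\begin{proof}
By Theorem \ref{INDEP} with $p=0$ and $\vec b=(1,\nu+1)$, the numbers $g_\nu(\alpha)$ and $g_\nu'(\alpha)$ are linearly independent over $\Qb$. Since $J_\nu'/J_\nu=\nu/z+g_\nu'/g_\nu$, we get i).

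The three-term recurrence gives $J_{\nu+h}=R_1(1/z)J_{\nu+1}+R_2(1/z)J_\nu$ with $R_1,R_2\in\Qb[X]$. The polynomial $R_1$ has leading coefficient $2^{h-1}(\nu+1)_{h-1}\neq0$. At a non-zero zero $z_0$ of $J_\nu$ we have $J_{\nu+1}(z_0)=-J_\nu'(z_0)\neq0$. If also $J_{\nu+h}(z_0)=0$, then $R_1(1/z_0)=0$, so $z_0$ is algebraic. This contradicts i) and proves ii).

For $\nu-1/2\notin\Z$, the differential Galois group of Bessel's equation over $\C(z)$ is $\mathrm{SL}_2(\C)$, see \cite{Kolchin}. This group has no non-trivial abelian quotient, so it is also the Galois group over $\C(z,z^\nu)$. The orbit of a non-zero solution has dimension $2$. Hence $J_\nu$ and $J_\nu'$, and therefore also $g_\nu$ and $g_\nu'$, are algebraically independent over $\C(z,z^\nu)$. Part iii) now follows from Theorem \ref{MAIN} ii).
\end{proof}

Because of the factor $(\alpha/2)^\nu/\Gamma(\nu+1)$, the theorem does not decide whether $J_\nu(\alpha)$ itself is transcendental. The same limitation is present in Siegel's theorem for rational orders that are not integers.

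\end{document}
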